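\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\spec}{\mathit{spec}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\newcommand{\qed}{\hspace*{\fill}$\square$\par\medskip}
\begin{document}

\title{Spectral Gaps for the Dirac Operator\\
in Towers of Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Every closed hyperbolic manifold with virtually special fundamental group,
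in particular every closed hyperbolic 2- or 3-manifold, has a tower of finite
spin coverings on which the Dirac operator is uniformly invertible.
The gap can be placed at any finite set of real numbers, and the tower can be
taken to be a family of expanders.
For an arbitrary self-adjoint elliptic operator on a closed manifold with large
fundamental group we obtain a gap at any point outside a countable set.
We also construct towers whose spectra all lie in one nowhere dense set.
The metric is never changed.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper is concerned with gaps in the Dirac spectrum of hyperbolic manifolds
which survive when the volume tends to infinity.
By a {\em tower} over $M$ we mean a sequence
$M \leftarrow M_1 \leftarrow M_2 \leftarrow \cdots$ of connected finite
Riemannian coverings whose degrees over $M$ tend to infinity.
An operator given on $M_1$ has a {\em gap at} $\lambda\in\R$ along the tower if
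one neighborhood of $\lambda$ misses the spectra of its lifts to all $M_i$.
A tower of closed manifolds is {\em expanding} if the first positive
eigenvalues of the Laplace-Beltrami operators stay away from zero.

We recall the situation for the Laplace operator first.
Gaps below the spectrum of the model space are well studied.
On surfaces they can fill almost all of $(0,1/4)$, by work of Hide and Magee
\cite{HM}.
Much less is known inside the spectrum of the model space.
For simple Lie groups of higher rank no such gaps exist \cite{seven}.
For cubic graphs, in contrast, Koll\'ar and Sarnak \cite{KS} showed that every
point of $[-3,3)$ can be gapped.
They asked whether all, or any, points of $[1/4,\infty)$ can be gapped by
closed hyperbolic surfaces.
Gaps on coverings can be created by deforming the metric \cite{LP,ACP},
but those constructions do not keep the curvature constant.

For the Dirac operator $D$ every point lies inside the spectrum of the model
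space. On $H^n$ one has
\begin{equation}
\spec(D) = \R, \qquad \spec_p(D) = \emptyset,
\label{model}
\end{equation}
see \cite{CH} and \cite[Section 3]{Baer}.
Hence there is no gap along a tower with unbounded injectivity radius.
This rules out principal congruence coverings and the usual random coverings.
On the other hand, the spin structure is at our disposal.
B\"ar \cite{Baer} showed how much depends on it.
On a hyperbolic manifold of finite volume the spectrum is discrete if the spin
structure is nontrivial along all cusps, and it is $\R$ otherwise.

Answering a question of Sarnak, Adve and Giri \cite{AG} constructed a tower of
cyclic coverings of one particular surface of genus two along which $D$ has a
gap at $0$.
Their proof uses theta characteristics, and their tower is not expanding.
They asked whether functions and spinors can have a uniform gap simultaneously.
The related problem for coexact 1-forms on hyperbolic 3-manifolds was treated,
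again by special constructions, in \cite{AAGLZ} and \cite{LL}.

Our main result says that no special geometry is needed.
Its hypothesis is satisfied by {\em all} closed hyperbolic manifolds of
dimension 2 and 3, and by the closed arithmetic manifolds of simplest type in
every dimension.

{\bf Theorem \ref{main}.}
{\em Let $M$ be a closed hyperbolic manifold with virtually special fundamental
group. Let $\Lambda\subset\R$ be finite.

Then there are an expanding tower $(M_i)$ over $M$, a spin structure on $M_1$,
and $\delta>0$ such that for the lifted spin structures
$$
\mathrm{dist}\big(\spec(D^{M_i}),\Lambda\big) \ge \delta
\qquad\mbox{for all } i .
$$}

The case $\Lambda=\{0\}$ answers the question of Adve and Giri, in every
dimension and over every closed hyperbolic surface.

To get started one needs a single covering without harmonic spinors.
Generic metrics have no more harmonic spinors than index theory demands
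\cite{ADH}, but this says nothing about the hyperbolic metric, which can have
more \cite{RRT}.
On a surface a suitable spin structure exists because not all theta constants
vanish.
On the double of a spin manifold with totally geodesic boundary it is provided
by the invertible double \cite[Ch.~9]{BW}.
For a general manifold we prove the following analog of the virtual fibering
theorems of Agol \cite{Agol1} and Kielak \cite{Kielak}.

{\bf Theorem \ref{vanishing}.}
{\em Let $M$ be a closed Riemannian manifold with virtually RFRS fundamental
group. Let $P$ be a self-adjoint elliptic differential operator of first order
whose lift to the universal covering has no $L^2$-kernel.

Then there are a finite covering $X\to M$ and a character
$\sigma:\pi_1(X)\to\{\pm1\}$ such that the lift of $P$ to $X$, twisted by
$\sigma$, is invertible.}

For $P=D$ the twist is a change of spin structure.
Some twisting is unavoidable, because eigenvalues of $M$ persist in all
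coverings.
If we discard countably many values of $\lambda$, then it is not needed, and
the method applies to any elliptic operator.

{\bf Theorem \ref{generic}.}
{\em Let $M$ be a closed Riemannian manifold with large fundamental group.
Let $P$ be a self-adjoint elliptic differential operator of positive order.

For every $\lambda\in\R$ outside a countable set there is an expanding tower
over $M$ along which $P$ has a gap at $\lambda$.

Moreover, there is a tower $(M_i)$ over $M$ for which
$\bigcup_i \spec(P^{M_i})$ is nowhere dense in $\R$.}

Thus in the question of Koll\'ar and Sarnak all but countably many points can
be gapped, and this happens among the coverings of any given closed hyperbolic
surface.
Together with B\"ar's dichotomy the method also handles cusps.

{\bf Theorem \ref{cusps}.}
{\em Let $M$ be a noncompact hyperbolic 2- or 3-manifold of finite volume.
Then some finite covering $X$ of $M$ has a spin structure with the following
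properties.
For every $\lambda$ outside a countable set, $D$ has a gap at $\lambda$ along
some tower over $X$.
For some tower over $X$ the union of the Dirac spectra is nowhere dense.
In dimension 2 we can also arrange a tower over $X$ with a gap at $0$.}

We do not determine the countable exceptional sets, and we do not prove
Theorem \ref{vanishing} for manifolds with cusps.
No explicit value of $\delta$ is obtained.

The gaps arise from weak coupling.
A long piece of a covering carries exponentially many spin structures, but its
effect on a passing wave is described by a point in a fixed compact space.
So two of these spin structures have almost the same effect.
Their difference defines a double covering whose two sheets are connected
topologically but are almost decoupled for the Dirac equation.
Three such couplings allow us to join copies of one manifold along large
graphs without losing invertibility.
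The main work is to keep the coupling small compared with the gap of the
pieces.

Sections 1 and 2 contain the facts about fundamental groups and flat twists
which we need.
Theorem \ref{vanishing} is proved in Section 3.
Section 4 reduces the invertibility of an operator on a long ring to a question
about a product of matrices.
Sections 5 and 6 answer this question in two ways, which give
Theorems \ref{main} and \ref{generic}.
Cusps are discussed in Section 7.


\section{Coverings of Hyperbolic Manifolds}

All manifolds are connected, and $F$ denotes the free group on two generators
$a$ and $b$.
A group is {\em large} if a subgroup of finite index maps onto $F$.
We call a group {\em virtually special} if a subgroup of finite index embeds
into a finitely generated right-angled Artin group.
This holds for closed hyperbolic surfaces, for closed hyperbolic 3-manifolds
\cite{Agol2}, and for closed arithmetic hyperbolic manifolds of simplest type
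\cite{BHW}.

A group $\Gamma$ is {\em RFRS} if it has normal subgroups
$\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ of finite index with trivial
intersection such that $\Gamma_{i+1}$ contains
$$
K_i := \ker\big(\Gamma_i\to H_1(\Gamma_i;\Q)\big).
$$
We will use the following known results.
\begin{itemize}
\item[(G1)] Virtually special groups are virtually RFRS \cite{Agol1}.
\item[(G2)] A nonabelian subgroup of a finitely generated right-angled Artin
group maps onto $F$ \cite{AM}.
\item[(G3)] A closed hyperbolic manifold has a finite covering which is spin
\cite{Sullivan}.
\item[(G4)] There is a decreasing sequence of subgroups of finite index in $F$
which defines an expanding tower for every closed Riemannian manifold $X$ and
every epimorphism $\pi_1(X)\to F$.
For this one embeds $F$ into $SL_2(\Z)$ with finite index, takes the congruence
subgroups of level $3^i$, and combines Selberg's theorem with the comparison of
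coverings and their Schreier graphs \cite{Brooks,Lubotzky}.
\end{itemize}

The next observation is also known, compare \cite{OS}.

\begin{lemma}
\label{rfrs}
Let $\Gamma$ be finitely generated and RFRS.
Then the $K_i$ form a decreasing sequence of normal subgroups with trivial
intersection, the groups $\Gamma_i/K_i$ are free abelian of finite rank, and
the groups $\Gamma/K_i$ are torsion free.
\end{lemma}

{\sc Proof.}
Only the last claim needs an argument.
Let $g\notin K_i$ and let $j\le i$ be maximal with $g\in\Gamma_j$.
Then $g\notin K_j$, by assumption if $j=i$ and because
$K_j\subset\Gamma_{j+1}$ if $j<i$.
Hence no positive power of $g$ lies in $K_j\supset K_i$.
\qed


\section{Generalities about Twisted Spectra}

\begin{definition}
A triple $(X,P,h)$ is {\bf admissible} if $h:\pi_1(X)\to F$ is an epimorphism
and one of the following holds.
\begin{itemize}
\item $X$ is a closed Riemannian manifold and $P$ is a self-adjoint elliptic
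differential operator of positive order on a Hermitian vector bundle.
\item $X$ is a hyperbolic manifold of finite volume whose spin structure is
nontrivial along all cusps, $P$ is a finite direct sum of operators $D-\lambda$
with $\lambda\in\R$, and $h$ is trivial on the fundamental groups of the cusps.
\end{itemize}
\end{definition}

Here nontrivial means that the Dirac operator of the cusp cross section has no
kernel.
In both cases $P$ has compact resolvent; in the second case this is
\cite[Thm.~1]{Baer}.
We write $H$ for the domain of $P$, or of a lift of $P$, with the graph norm.

The epimorphism $h$ is induced by a map from $X$ to a wedge of two circles
which sends the cusps to the base point.
Make it smooth away from the preimage of the base point and pull back a bump
form of integral one from each circle.
This gives closed 1-forms $\alpha$ and $\beta$ with disjoint compact supports.
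Let $\rho$ be a unitary representation of $F$ on a separable Hilbert space
$\HH$.
Write $\rho(a)=e^{iA}$ and $\rho(b)=e^{iB}$ with $A,B$ bounded and
self-adjoint.
With suitable orientations the associated flat bundle is given by the
connection $d+iA\alpha+iB\beta$.
The twisted operator $P_\rho$ differs from $P\otimes 1$ by a symmetric
operator of lower order with compact support. Hence it is self-adjoint.
We put
$$
\spec_F(P) := \overline{\bigcup\nolimits_\rho \spec(P_\rho)} .
$$

Twisting on a finite covering is equivalent to twisting on the base by the
induced representation.
In particular, $\spec_F(P)$ contains the spectrum of $P$ on each covering
defined by a subgroup of finite index in $F$.

\begin{definition}
Let $F'$ be a proper subgroup of finite index in $F$ and let $X'\to X$ be the
corresponding covering.
Let $h'$ be the composition of $h:\pi_1(X')\to F'$ with an epimorphism
$F'\to F$.
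We call $(X',P',h')$ a {\bf refinement} if $P'$ is the lift of $P$, and a
{\bf signed refinement} if $P'$ is this lift twisted by a character
$F'\to\{\pm1\}$.
\end{definition}

Signed refinements are again admissible, since the cusps and their spin
structures lift unchanged.
Inducing from $F'$ to $F$ shows
\begin{equation}
\spec_F(P')\subset\spec_F(P).
\label{monotone}
\end{equation}

\begin{lemma}
\label{virtual}
Let $W$ be a finitely generated group with a nonabelian free subgroup of finite
index.
Let $F^1$ be a proper subgroup of finite index in $F$, with covering $X^1$.
Let $\sigma:F^1\to\{\pm1\}$ be a character and let $\kappa:F^1\to W$ be a
homomorphism whose image has finite index.
Suppose there is $\delta>0$ such that, for all unitary representations $\pi$ of
$W$, the operator $P$ on $X^1$ twisted by $\sigma\otimes(\pi\circ\kappa)$ has
no spectrum in $(-\delta,\delta)$.

Then there is a signed refinement with $0\notin\spec_F(P')$.
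If $\sigma$ is trivial, it is a refinement.
\end{lemma}

{\sc Proof.}
Choose a nonabelian free subgroup $W'\subset\kappa(F^1)$ of finite index in $W$
and an epimorphism $W'\to F$.
Put $F'=\kappa^{-1}(W')$ and twist by $\sigma|_{F'}$.
For every unitary representation $\rho$ of $W'$ the representation
$\Ind_{F'}^{F^1}\big(\sigma\otimes(\rho\circ\kappa)\big)$ is a direct summand
of $\sigma\otimes\big((\Ind_{W'}^W\rho)\circ\kappa\big)$.
\qed


\section{Virtual Vanishing of Harmonic Spinors}

On a deep covering the kernel is, on average over all twists by characters,
small compared with the degree.
An integrality property will force it to vanish.
The following lemma is an analytic version of the $K_0$-argument of Farkas and
Snider \cite{FS} for group rings.

\begin{lemma}
\label{integral}
Let $G$ be a torsion free group with a normal subgroup $A\cong\Z^k$ of finite
index $N$.
Let $\Alg$ be the convolution algebra of complex functions on $G$ which decay
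at some exponential rate in the word length.
Let $\OO$ be the subalgebra of functions supported in $A$.

Then $\OO$ is an integral domain, and the rank over $\OO$ of every finitely
generated $\Alg$-module is divisible by $N$.
\end{lemma}

{\sc Proof.}
Fourier transformation identifies $\OO$ with the domain of complex valued real
analytic functions on the torus $\hat A=(S^1)^k$.
This ring is Noetherian by Frisch's theorem \cite{Frisch}.
If finitely many $f_j$ have no common zero, then $\sum|f_j|^2$ is a unit.
Hence every maximal ideal is the ideal of a point $c$, and it is generated by
the regular sequence $z_1-c_1,\ldots,z_k-c_k$.
Thus $\OO$ is regular and has global dimension $k$.

The algebra $\Alg$ is free over $\OO$, a basis being given by coset
representatives $g_1,\ldots,g_N$.
So $\Alg$ is Noetherian, and a finitely generated $\Alg$-module has a
resolution by finitely generated free ones.
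The $k$-th syzygy is projective over $\OO$.
Averaging a splitting over $G/A$ shows that it is projective over $\Alg$.
Since rank is additive, it suffices to treat modules $\Alg^m e$ where
$e=(e_{jl})$ is an idempotent matrix over $\Alg$.

The rank of $\Alg^m e$ is the trace over $\OO$ of right multiplication by $e$.
This trace is $\sum_{i,j} g_i\,(e_{jj}|_A)\,g_i^{-1}$.
Evaluating at the neutral element we find that the rank is
$N\sum_j e_{jj}(1)$.
The last sum is the canonical trace of an idempotent matrix over
$\ell^1(G)\subset C^*_r(G)$.
The amenable group $G$ satisfies the Baum-Connes conjecture \cite{HK}.
For torsion free groups this conjecture and Atiyah's $L^2$-index theorem imply
that the canonical trace is integral on $K_0(C^*_r(G))$, see
\cite[Ch.~6]{Valette}.
\qed

\begin{theorem}
\label{vanishing}
Let $M$ be a closed Riemannian manifold with virtually RFRS fundamental
group. Let $P$ be a self-adjoint elliptic differential operator of first order
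whose lift to the universal covering has no $L^2$-kernel.

Then there are a finite covering $X\to M$ and a character
$\sigma:\pi_1(X)\to\{\pm1\}$ such that the lift of $P$ to $X$, twisted by
$\sigma$, is invertible.
\end{theorem}

{\sc Proof.}
We may assume that $\Gamma=\pi_1(M)$ is RFRS.

{\em Step 1.}
We start with the easy half of L\"uck approximation \cite{Lueck}.
Choose $f\ge0$ with $f(0)=1$ whose Fourier transform is smooth and compactly
supported.
Let $\tilde P$ be the lift of $P$ to the universal covering $\tilde M$.
By finite propagation speed the smooth kernel $k_t$ of $f(t\tilde P)$ is
supported within bounded distance from the diagonal.
Let $\mathcal F$ be a relatively compact fundamental domain.
The spectral measure $\nu$ of $\tilde P$ with respect to the $\Gamma$-trace has
polynomial growth and no atom at $0$.
By dominated convergence we can fix $t$ so large that
$$
\vartheta := \int_{\mathcal F}\tr k_t(x,x)\,dx = \int_\R f(ts)\,d\nu(s) < 1 .
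$$
By Lemma \ref{rfrs} there is $i$ such that $k_t(x,gx)=0$ for all $x$ and all
$g\in K_i-\{1\}$.
Put $G=\Gamma/K_i$, $A=\Gamma_i/K_i$, and $N=[G:A]$.
For $\chi\in\hat A$ let $P_\chi$ be the operator on $\tilde M/\Gamma_i$ twisted
by $\chi$. Let
$$
r := \min_\chi\dim\ker P_\chi .
$$
The kernel of $f(tP_\chi)$ is the sum of the $\Gamma_i$-translates of $k_t$
weighted by $\chi$.
Integration over $\hat A$ leaves only the terms from $K_i$. Therefore
\begin{equation}
r \le \int_{\hat A}\tr f(tP_\chi)\,d\chi = N\vartheta < N .
\label{small}
\end{equation}

{\em Step 2.}
Suppose $r\ge1$.
The Bloch transformation
$\psi\mapsto\psi_\chi=\sum_{g\in A}\chi(g)^{-1}\psi\circ g$ identifies the
exponentially decaying $L^2$-sections on $\tilde M/K_i$ with the real analytic
families of $\chi$-equivariant sections.
It turns the action of $\OO$ into multiplication by functions of $\chi$.

There is a nonzero exponentially decaying solution of $P\psi=0$ on
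$\tilde M/K_i$.
This is standard Floquet theory \cite[Ch.~4]{Kuchment} and can be seen as
follows.
The operators $B_\chi=(1+P_\chi^2)^{-\dim M}$ form a real analytic family of
trace class operators. Hence
$$
\det\big(1-(1-s)B_\chi\big)\cdot\big(1-(1-s)B_\chi\big)^{-1}
$$
is analytic in $(\chi,s)$, also at $s=0$.
Let $C_\chi$ be its coefficient of $s^{r-1}$.
It is a positive multiple of the projection onto $\ker P_\chi$ where this
kernel has dimension $r$, and it vanishes elsewhere.
Apply $C_\chi$ to the Bloch transform of a suitable compactly supported section
and transform back to obtain $\psi$.

The module $\Alg\psi$ consists of exponentially decaying solutions.
By analyticity it is torsion free over $\OO$, so its rank is at least $1$.
For any $r+1$ elements, the Gram matrix of their Bloch transforms has entries
in $\OO$.
Its determinant vanishes on the nonempty open set where $\dim\ker P_\chi=r$,
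hence identically.
A nonzero vector of $\OO^{r+1}$ in its kernel gives a linear relation between
the elements.
Thus the rank of $\Alg\psi$ lies between $1$ and $r$.
This contradicts (\ref{small}) and Lemma \ref{integral}. So $r=0$.

{\em Step 3.}
If $A$ is trivial we are done.
Otherwise, the open set of $\chi$ for which $P_\chi$ is invertible contains a
character of finite order.
This character lies on a circle $\{z^{\,l}\ |\ z\in S^1\}$ where $l:A\to\Z$ is
an epimorphism.
By the analytic Fredholm theorem only finitely many points of the circle give
noninvertible operators.
The sets $\{z\ |\ z^n=-1\}$ for $n=2,4,8,\ldots$ are pairwise disjoint, so one
of them avoids these points.
The sum of the characters $z^{\,l}$ with $z^n=-1$ is induced from the character
$\sigma=(-1)^{l/n}$ of $l^{-1}(n\Z)$.
Let $X$ be the covering which belongs to this subgroup.
\qed


\section{Periodic Manifolds with Defects}

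Let $(X,P,h)$ be admissible.
Let $Y\to X$ be the infinite cyclic covering given by $a\mapsto1$,
$b\mapsto0$.
On $Y$ we have $\alpha=d\varphi$, and a generator $\tau$ of the deck group
satisfies $\varphi\circ\tau=\varphi+1$.
We normalize $\varphi$ so that the lift of $\beta$ is $\sum_{j\in\Z}\beta_j$
with $\beta_j$ compactly supported in $\{\varphi=j\}$.
Commutators of $P$ with functions of $\varphi$ have lower order and are
supported over the compact set $\mathrm{supp}\,\alpha$.
For this reason the cusps play no role in what follows.

For $\zeta\in\C$ the operator $P(\zeta)=e^{-i\zeta\varphi}Pe^{i\zeta\varphi}$
descends to $X$.
In this section we assume that
\begin{equation}
P(\zeta)\mbox{ is invertible for some }\zeta\in\R .
\label{noflat}
\end{equation}
By the analytic Fredholm theorem the set of $\zeta$ for which $P(\zeta)$ is not
invertible is discrete. It is also $2\pi$-periodic.
Fix $\gamma>0$ such that it has no point with
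$0<|\mathrm{Im}\,\zeta|\le\gamma$.
As in \cite{Taubes}, the Bloch transformation shows that on $Y$
\begin{equation}
P: e^{\pm\gamma\varphi}H\to e^{\pm\gamma\varphi}L^2
\label{weighted}
\end{equation}
are isomorphisms. Denote their inverses by $R_\pm$. Put
$$
E := \{u\in\cosh(\gamma\varphi)H\ |\ Pu=0\},
\qquad \Phi u := u\circ\tau .
$$

\begin{lemma}
\label{channels}
The space $E$ has finite dimension and all eigenvalues of $\Phi$ on $E$ have
modulus one.
\end{lemma}

{\sc Proof.}
Let $\eta$ be a smooth function of $\varphi$ which is $0$ for $\varphi\le-1$
and $1$ for $\varphi\ge1$.
For $u\in E$ we have $\eta u=R_+[P,\eta]u$ and $(\eta-1)u=R_-[P,\eta]u$.
So the identity of $E$ equals $(R_+-R_-)[P,\eta]$, which is compact by
Rellich's lemma.
An eigenvector of $\Phi$ with eigenvalue $e^{i\zeta}$ has
$|\mathrm{Im}\,\zeta|<\gamma$ and gives an element of $\ker P(\zeta)$.
Hence $\zeta$ is real.
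\qed

In particular, $\|\Phi^j\|$ grows at most polynomially in $|j|$.
We norm $E$ by the $L^2$-norm over $\{|\varphi|\le r_0\}$, with $r_0$ fixed and
large enough. The case $E=0$ is allowed throughout.

Now we insert a defect.
For $t=e^{i\theta}\in S^1$ let $P_t$ be the operator on $Y$ twisted by
$d+i\theta\beta_0$.
Changing $\theta$ by $2\pi$ amounts to a gauge transformation which equals $1$
away from the defect.
We call $t$ {\em good} if $P_t$ is an isomorphism in (\ref{weighted}) for both
signs.
The difference $V_t=P_t-P$ is compact between these spaces and polynomial in
$\theta$, and $t=1$ is good.
Hence {\em all but finitely many $t$ are good}.
For good $t$ denote the inverses by $R^t_\pm$ and let $E_t$ be the kernel of
$P_t$ in $\cosh(\gamma\varphi)H$.

\begin{lemma}
\label{defect}
Let $t$ be good.
For $u\in E_t$ there are unique $u^\pm\in E$ with
$u-u^\pm\in e^{\mp\gamma\varphi}H$, and both maps $u\mapsto u^\pm$ are
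isomorphisms $E_t\to E$.

To each $v\in H$ supported in a bounded range of $\varphi$ one can linearly
assign $u\in E_t$ such that
\begin{equation}
\left\|\frac{v-u}{\cosh(\gamma\varphi)}\right\|_{L^2}
\le C\left\|\frac{P_tv}{\cosh(\gamma\varphi)}\right\|_{L^2}.
\label{approx}
\end{equation}
\end{lemma}

{\sc Proof.}
Put $u^\pm=u+R_\mp V_tu$. The inverse map is $u=u^\pm-R^t_\mp V_tu^\pm$.
Uniqueness follows from (\ref{weighted}).
For the second part split $P_tv=w_++w_-$ into its restrictions to
$\{\varphi\ge0\}$ and $\{\varphi<0\}$ and put $u=v-R^t_+w_+-R^t_-w_-$.
\qed

The {\em transfer matrix} $T_t\in GL(E)$ is defined by $T_tu^-=u^+$.
Note that $T_1=1$.

Fix a finite set $\mathcal G$ of good numbers.
Let $U$ be a unitary operator on $\HH$ with spectrum in $\mathcal G$ and with
spectral projections $\Pi_t$. We put
$$
P_U=\sum_t P_t\otimes\Pi_t,\qquad
E_U=\bigoplus_t E_t\otimes\Pi_t\HH,\qquad
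T(U)=\sum_t T_t\otimes\Pi_t .
$$
Lemma \ref{defect} carries over to $P_U$, with constants independent of $U$ and
$\HH$.

The manifold $X_N=Y/\tau^N$ belongs to a subgroup $F_N\subset F$.
This is the fundamental group of a cycle of $N$ edges with a loop at each
vertex.
It is free on $a^N$ and on the loops $b_j$, $j\in\Z/N$, where $b_j$ is dual to
$\beta_j$.

\begin{definition}
A {\bf ring} with spacing $\ell$ and $m$ defects consists of integers
$n_1<\cdots<n_{m+1}=n_1+N$ with $\ell_j:=n_{j+1}-n_j\in[\ell,3\ell/2]$, a sign
$z=\pm1$, and unitary operators $U_1,\ldots,U_m$ on $\HH$ with spectrum in
$\mathcal G$.
It defines a representation of $F_N$ by $a^N\mapsto z$, $b_{n_j}\mapsto U_j$,
all other loops being sent to $1$.
Its {\bf monodromy} is the operator
$$
\MM = z\cdot\Phi^{\ell_m}T(U_m)\cdots\Phi^{\ell_1}T(U_1)
\qquad\mbox{on } E\otimes\HH .
$$
\end{definition}

\begin{proposition}
\label{gluing}
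{\em (Gluing Principle)}
\newline
There is a constant $C_0$, depending only on the data fixed above and on
$\mathcal G$, with the following property.
Suppose that for a ring with spacing $\ell\ge C_0$ and $m$ defects the operator
$1-\MM$ is invertible with
$$
\|(1-\MM)^{-1}\|\le K,\qquad 1\le K\le \ell^{-C_0m}e^{\gamma\ell/5}.
$$
Then the twisted operator on $X_N$ has no spectrum in
$(-e^{-2\gamma\ell},e^{-2\gamma\ell})$.
\end{proposition}

{\sc Proof.}
Constants $C$ may change from line to line and do not depend on the ring.
Let $u$ be in the domain of the twisted operator and let $w$ be its image.
We write $\|u\|$ and $\|w\|$ for the $L^2$-norms on $X_N$ and put
$$
\varepsilon := e^{-\gamma\ell/5}\|u\|+e^{\gamma\ell}\|w\| .
$$
Regard $u$ as an $\HH$-valued section on $Y$ with $u\circ\tau^N=zu$.
Put $v_j=u\circ\tau^{n_j}$ and $U_{m+1}=U_1$.
On $\{|\varphi|<\ell\}$ the operator acting on $v_j$ is $P_{U_j}$.

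Let $\eta$ be a function of $\varphi$ which is $1$ for $|\varphi|\le\ell-2$ and
$0$ for $|\varphi|\ge\ell-1$, with derivatives bounded independently of $\ell$.
The interior elliptic estimate gives
$\|[P,\eta]v_j\|_{L^2}\le C(\|u\|+\|w\|)$. Hence
$$
\left\|\frac{P_{U_j}(\eta v_j)}{\cosh(\gamma\varphi)}\right\|_{L^2}
\le C\big(\|w\|+e^{-\gamma\ell}\|u\|\big).
$$
Let $u_j\in E_{U_j}$ be assigned to $\eta v_j$ by Lemma \ref{defect} and put
$x_j=u_j^-\in E\otimes\HH$.
Then $x_{m+1}=zx_1$.
From (\ref{approx}) we get $\|x_j\|\le C(\|u\|+\|w\|)$ and
\begin{equation}
\|v_j-u_j\|_{L^2(|\varphi|\le4\ell/5)}\le C\varepsilon .
\label{local}
\end{equation}

We compare neighboring defects halfway between them.
Let $r=\lfloor\ell_j/2\rfloor$ and $Z=\{|\varphi-r|\le r_0\}$.
For large $\ell$ both $Z$ and $\tau^{-\ell_j}Z$ lie in
$\{|\varphi|\le4\ell/5\}$.
The norm of $u_j-u_j^+$ on $Z$ is at most $Ce^{-\gamma\ell/2}\|x_j\|$.
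So $v_j$ differs from $T(U_j)x_j$ by at most $C\varepsilon$ on $Z$.
Likewise, $v_{j+1}=v_j\circ\tau^{\ell_j}$ differs from $x_{j+1}$ by at most
$C\varepsilon$ on $\tau^{-\ell_j}Z$.
This means
$\|\Phi^{r}(\Phi^{-\ell_j}x_{j+1}-T(U_j)x_j)\|\le C\varepsilon$.
By polynomial growth,
$$
\|x_{j+1}-\Phi^{\ell_j}T(U_j)x_j\|\le\ell^C\varepsilon ,
\qquad \|\Phi^{\ell_j}T(U_j)\|\le\ell^C .
$$
Going once around the ring we obtain $\|(1-\MM)x_1\|\le\ell^{Cm}\varepsilon$,
and then $\|x_j\|\le K\ell^{Cm}\varepsilon$ for all $j$.

By Lemmas \ref{channels} and \ref{defect} the norm of $u_j$ on
$\{|\varphi|\le\ell\}$ is at most $\ell^C\|x_j\|$.
The regions in (\ref{local}) cover $X_N$. Therefore
$$
\|u\|\le K\ell^{Cm}\big(e^{-\gamma\ell/5}\|u\|+e^{\gamma\ell}\|w\|\big).
$$
If $C_0\ge C+2$, then $K\ell^{Cm}\le\frac12e^{\gamma\ell/5}$ and we conclude
$\|u\|\le e^{2\gamma\ell}\|w\|$.
\qed


\section{Gaps at Prescribed Points}

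\begin{proposition}
\label{signed}
Let $(X,P,h)$ be admissible and let $P$ be invertible.
Then there is a signed refinement with $0\notin\spec_F(P')$.
\end{proposition}

Since the spectral parameter is prescribed, $\Phi$ may have Jordan blocks and
long products of transfer matrices may degenerate.
Passing to the semisimplification will keep the relevant losses polynomial in
$\ell$.

{\sc Proof.}
Condition (\ref{noflat}) holds with $\zeta=0$.
Choose $n\in\{2,4,8,\ldots\}$ such that all roots of $t^n=-1$ are good and let
$\mathcal G$ be the set of these roots.
Let $c$ be the cyclic permutation matrix of size $n$ with one entry $1$
replaced by $-1$. Then $c^n=-1$, and both $c$ and $-c$ have spectrum
$\mathcal G$.
On $V=E\otimes\C^n$ we have the operators $\Phi$ and $T_\pm:=T(\pm c)$.
Let $G\subset GL(V)$ be the group they generate.

Choose a composition series of the $G$-module $V$, and a Hermitian product on
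$V$ to split it.
Every $g\in G$ is block triangular.
Let $\bar g$ be its block diagonal part and let $\hat g$ be the action of
$\bar g$ on the full exterior algebra $\bigwedge V$. Then
\begin{equation}
\tr\hat g=\det(1+\bar g),\qquad
|\hat g|^2=\det(1+\bar g^*\bar g),
\label{exterior}
\end{equation}
where $|\cdot|$ is the Hilbert-Schmidt norm.

Let $\ell$ be a large integer. All constants below are independent of $\ell$.
An {\em $\ell$-word} is a nonempty product of factors $\Phi^{j}T_\pm$ with
$\ell\le j\le3\ell/2$. Its length is the number of factors.

{\em Step 1. For every $g\in G$ there are $\ell$-words $f_1,f_2,f_3$ of length
at most $C$ with}
\begin{equation}
|\det(1+\bar f_3\bar g\bar f_2\bar g\bar f_1\bar g)|\ge\ell^{-C}|\hat g|^3 ,
\label{nondeg}
\end{equation}
{\em where $C$ does not depend on $g$.}

The representation $g\mapsto\bar g$ is completely reducible.
By Chevalley's theorem \cite{Chevalley}, tensor products of finite dimensional
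completely reducible complex representations of any group are completely
reducible.
Hence $g\mapsto\hat g$ is completely reducible and the algebra $\mathcal B$
spanned by all $\hat g$ is semisimple.
For $0\ne x\in\mathcal B$ there is therefore $y\in\mathcal B$ with $xyx=x$.
Then $yx$ is a nonzero idempotent, so $\tr(yxyxyx)\neq0$.

The inverse of a matrix is a polynomial in the matrix, and
$\mathcal B=\mathcal B\hat T_+$.
So $\mathcal B$ is spanned by the $\hat w$ where $w$ runs through a finite set
of nonempty products of factors $\Phi^eT_\pm$, $e\ge0$.
By multilinearity and compactness of the unit sphere of $\mathcal B$ there is
$c_0>0$ with
$$
\max_{w_1,w_2,w_3}|\tr(\hat w_3x\hat w_2x\hat w_1x)|\ge c_0|x|^3
\qquad\mbox{for all }x\in\mathcal B .
$$
Let $L$ be the degree of the minimal polynomial of $\hat\Phi$.
The powers of $\hat\Phi$ grow polynomially.
Hence $\hat\Phi^{e}=\hat\Phi^\ell\hat\Phi^{e-\ell}$ is a linear combination of
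$\hat\Phi^\ell,\ldots,\hat\Phi^{\ell+L-1}$ with coefficients bounded by
$\ell^C$.
Thus each $\hat w$ is a combination of boundedly many $\hat f$, where the $f$
are $\ell$-words of bounded length and the coefficients are bounded by
$\ell^C$.
Taking $x=\hat g$ and using (\ref{exterior}) we get (\ref{nondeg}).

{\em Step 2. A linear system with bounded coefficients.}
For $g\in G$ put
$$
A(g)=(1+\bar g^*\bar g)^{-1/2},\qquad B(g)=\bar gA(g).
$$
Both have norm at most $1$, and $\det A(g)=|\hat g|^{-1}$.
With $f_1,f_2,f_3$ as in Step 1 consider the map
\begin{equation}
(y_1,y_2,y_3)\mapsto
(A_1y_1+\bar f_3B_3y_3,\ A_2y_2-\bar f_1B_1y_1,\ A_3y_3-\bar f_2B_2y_2).
\label{system}
\end{equation}
For $A_i=A(g)$ and $B_i=B(g)$ it is an endomorphism of $V^3$ with determinant
$$
|\hat g|^{-3}\det(1+\bar f_3\bar g\bar f_2\bar g\bar f_1\bar g)
$$
and norm at most $\ell^C$.
By (\ref{nondeg}) and Cramer's rule its inverse has norm at most $\ell^{C}$.
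The same holds after tensoring with a Hilbert space $\HH$.
Hence there is $C_1$, {\em independent of $g$}, such that (\ref{system}) has an
inverse of norm at most $\ell^{C_1}$ for all operators $A_i,B_i$ on
$V\otimes\HH$ within distance $\ell^{-C_1}$ from $A(g)\otimes1$ and
$B(g)\otimes1$ respectively.

{\em Step 3. Two sign patterns with almost the same effect.}
For $\omega\in\{\pm\}^k$ put
$$
g_\omega=\Phi^\ell T_{\omega_k}\cdots\Phi^\ell T_{\omega_1}.
$$
The $2^k$ pairs $(A(g_\omega),B(g_\omega))$ lie in a fixed bounded subset of a
finite dimensional space.
This set can be covered by $\ell^{C}$ sets of diameter $\ell^{-C_1}$.
So for some $k\le C\log\ell$ there are $\omega\ne\omega'$ whose pairs are
within distance $\ell^{-C_1}$.
Write $g=g_\omega$ and $g'=g_{\omega'}$, and choose $f_1,f_2,f_3$ for $g$.

{\em Step 4. The ring.}
Let $W=\Z/2*\Z/2*\Z/2$ with generators $s_1,s_2,s_3$.
Let $\pi$ be any unitary representation of $W$ on $\HH$ and write
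$\pi(s_i)=1-2\Pi_i$ with orthogonal projections $\Pi_i$.
In the word $g_\omega$ replace the $j$-th defect $\omega_jc$ by
$\omega_jc\otimes\pi(s_i)$ if $\omega_j\ne\omega_j'$, and by
$\omega_jc\otimes1$ otherwise.
The resulting product is
$$
G_i=g\otimes(1-\Pi_i)+g'\otimes\Pi_i .
$$
Inserting the words $f_i$ and choosing $z=-1$ we get a ring on
$\C^n\otimes\HH$ with spacing $\ell$, with $m\le C\log\ell$ defects, and with
monodromy
$$
\MM=-f_3G_3f_2G_2f_1G_1 .
$$

Put $A_i=A(g)\otimes(1-\Pi_i)+A(g')\otimes\Pi_i$ and define $B_i$ in the same
way. Then Step 2 applies and $\bar G_i=B_iA_i^{-1}$.
Under the substitution $x_i=A_iy_i$, solving (\ref{system}) with right hand
side $(v,0,0)$ is equivalent to solving $(1-\bar\MM)x_1=v$.
Since $\|A_1\|\le1$, the operator $1-\bar\MM$ has an inverse of norm at most
$\ell^{C_1}$.
Now $\MM-\bar\MM$ is strictly block triangular with at most $\dim V$ blocks,
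and its norm is at most $\ell^{Cm}$.
The Neumann series terminates and gives
$$
\|(1-\MM)^{-1}\|\le\exp\big(C(\log\ell)^2\big).
$$
This bound and the combinatorics of the ring do not depend on $\pi$.
For large $\ell$ Proposition \ref{gluing} therefore gives a gap which is
uniform in $\pi$.

The representation of $F_N$ defined by the ring is
$\rho_0\otimes(\pi\circ\kappa)$.
Here $\rho_0$ maps $F_N$ onto the cyclic group generated by $c$, and
$\kappa:F_N\to W$ is onto because $\omega\ne\omega'$.
The representation $\rho_0$ is induced from the tautological character $\sigma$
of $F^1=\rho_0^{-1}(\{\pm1\})$.
So $\rho_0\otimes(\pi\circ\kappa)$ is induced from
$\sigma\otimes(\pi\circ\kappa)|_{F^1}$, and Lemma \ref{virtual} applies.
\qed

\begin{theorem}
\label{main}
Let $M$ be a closed hyperbolic manifold with virtually special fundamental
group. Let $\Lambda\subset\R$ be finite.

Then there are an expanding tower $(M_i)$ over $M$, a spin structure on $M_1$,
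and $\delta>0$ such that for the lifted spin structures
$$
\mathrm{dist}\big(\spec(D^{M_i}),\Lambda\big) \ge \delta
\qquad\mbox{for all } i .
$$
\end{theorem}

{\sc Proof.}
By (G3) we may assume that $M$ is spin and that $\pi_1(M)$ embeds into a
right-angled Artin group.
Put $P=\bigoplus_{\lambda\in\Lambda}(D-\lambda)$.
By (\ref{model}) and (G1) Theorem \ref{vanishing} applies.
Twisting $D$ by a character with values $\pm1$ gives the Dirac operator of
another spin structure.
So some finite covering $X$ has a spin structure for which $P$ is invertible.
By (G2) there is an epimorphism $h:\pi_1(X)\to F$.
Proposition \ref{signed} yields a finite covering $M_1=X'$ with a spin
structure and an epimorphism $h'$ such that the closed set $\spec_F(D^{X'})$ is
disjoint from $\Lambda$.
This set contains the Dirac spectra of the expanding tower given by (G4).
\qed

{\bf Remark.}
Constant curvature was used only through (\ref{model}) and the topology of $M$.
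The theorem holds for every closed Riemannian spin manifold whose fundamental
group is virtually special and not virtually abelian, provided no point of
$\Lambda$ is an $L^2$-eigenvalue on the universal covering.


\section{Gaps without Twisting}

Without signs the untwisted operator is always a direct summand, and the
pigeonhole principle says nothing about this particular summand.
We will make it one among very many summands and control the others by Ramsey
theory.
This requires a generic spectral parameter.

\begin{lemma}
\label{regular}
Let $(X,P,h)$ be admissible.
For all $\lambda\in\R$ outside a countable set, $P-\lambda$ satisfies
(\ref{noflat}) and its space $E$ has the following property.
There are coordinates $x_1,\ldots,x_r$ on $E$ in which $\Phi$ is diagonal, and
nonzero real numbers $\nu_1,\ldots,\nu_r$, such that
\begin{itemize}
\item all transfer matrices $T_t$ preserve the form
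$q(x)=\sum_l\mathrm{sign}(\nu_l)|x_l|^2$,
\item for all $\mu\in\R$ the matrix $\Psi_\mu=\diag(e^{i\mu\nu_l})$ lies in the
closure of $\{\Phi^j\ |\ j\in\Z\}$.
\end{itemize}
\end{lemma}

{\sc Proof.}
By \cite[Thm.~VII.3.9]{Kato} the operators $P(\zeta)$, $\zeta\in\R$, have
complete orthonormal systems of eigenvectors $\psi_j(\zeta)$ with eigenvalues
$\lambda_j(\zeta)$, all real analytic on $\R$.
We exclude the countably many critical values of the $\lambda_j$.
Then (\ref{noflat}) holds for $P-\lambda$.
Next consider the inverse functions of the $\lambda_j$ on the maximal intervals
where $\lambda_j'\ne0$.
For each finite integral linear combination $k$ of these countably many
functions we exclude the discrete set of $\lambda$ with $k(\lambda)\in2\pi\Z$
and $k'(\lambda)\neq0$.

Fix one of the remaining $\lambda$.
The eigenspaces of $\Phi$ have as bases the sections
$e^{i\zeta\varphi}\psi_j(\zeta)$ with $0\le\zeta<2\pi$ and
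$\lambda_j(\zeta)=\lambda$.
Call them $e_1,\ldots,e_r$.
Then $\Phi e_l=e^{ik_l(\lambda)}e_l$ where $k_l$ is one of the inverse
functions. Put $\nu_l=k_l'(\lambda)$.

Let $\eta$ be a smooth function of $\varphi$ which is $0$ near $-\infty$ and
$1$ near $+\infty$.
The Hermitian form $q(u,v)=(i[P,\eta]u,v)_{L^2(Y)}$ on $E$ does not depend on
$\eta$, because $P$ is symmetric. So it is $\Phi$-invariant.
The same expression on $E_t$ is also independent of $\eta$.
Translating $\eta$ to $\pm\infty$ gives $q(u^-,v^-)=q(u^+,v^+)$.
Thus $T_t$ preserves $q$.

Different eigenspaces of $\Phi$ are $q$-orthogonal.
To compute $q$ on one of them choose $\eta$ with $\sum_j\eta'(s-j)=1$.
The translates of $[P,\eta]$ then add up to $[P,\varphi]$.
Since $P'(\zeta)=e^{-i\zeta\varphi}\,i[P,\varphi]\,e^{i\zeta\varphi}$, we get
$$
q(e^{i\zeta\varphi}\psi_j,e^{i\zeta\varphi}\psi_{j'})
=(P'(\zeta)\psi_j,\psi_{j'})_{L^2(X)}=\lambda_j'(\zeta)\,\delta_{jj'} .
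$$
So $q(e_l,e_{l'})=\delta_{ll'}/\nu_l$, and $q$ is nondegenerate on each
eigenspace.
An eigenvector for $e^{i\zeta}$ in the image of $\Phi-e^{i\zeta}$ would be
$q$-orthogonal to its own eigenspace.
Hence $\Phi$ has no Jordan blocks and the $e_l$ form a basis of $E$.
Rescaling them gives the first assertion.

A character of the diagonal torus which is trivial on $\Phi$ is given by
integers $m_l$ with $\sum m_lk_l(\lambda)\in2\pi\Z$.
By the choice of $\lambda$ we have $\sum m_l\nu_l=0$, so the character is
trivial on $\Psi_\mu$.
The second assertion follows from Kronecker's theorem.
\qed

\begin{proposition}
\label{unsigned}
Let $(X,P,h)$ be admissible.
For every $\lambda\in\R$ outside a countable set there is a refinement with
$\lambda\notin\spec_F(P')$.
\end{proposition}

{\sc Proof.}
Take $\lambda$ as in Lemma \ref{regular} and work with $P-\lambda$.
Choose an odd prime $p$ such that all $p$-th roots of unity are good, and let
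$\mathcal G$ be the set of these roots.
For $s\in\Fp$ write $T[s]$ for the transfer matrix at $t=e^{2\pi is/p}$.

{\em Step 1. Scattering matrices.}
Give $E$ the standard Hermitian product of the coordinates $x_l$.
Let $\Pi_\pm$ be the projections onto the coordinates with $\pm\nu_l>0$, and
write $x_\pm=\Pi_\pm x$.
Let $g$ preserve $q$.
If $x_+=0$ and $(gx)_-=0$, then $0\ge q(x)=q(gx)\ge0$ and $x=0$. Hence
\begin{equation}
\Pi_++\Pi_-g\ \mbox{ is invertible.}
\label{block}
\end{equation}
So there is a unitary operator $S(g)$ on $E$ such that $y=gx$ is equivalent to
$$
y_++x_-=S(g)(x_++y_-).
$$
We have $S(1)=1$.
With $\Delta_\mu=\diag(e^{i\mu|\nu_l|})$ we have
$S(\Psi_\mu g\Psi_\mu)=\Delta_\mu S(g)\Delta_\mu$ for real $\mu$.
For unitary $S$ put
$$
R(S,\mu)=(1-\Delta_\mu S\Delta_\mu)^{-1}(\Pi_+-\Pi_-)+\Pi_- .
$$
If $y=\Psi_\mu g\Psi_\mu x$ and $w=x_++y_-$, then $x-y=v$ is equivalent to
$(1-\Delta_\mu S(g)\Delta_\mu)w=v_+-v_-$, and in this case $x=w+v_-$.
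Therefore
\begin{equation}
(1-\Psi_\mu g\Psi_\mu)^{-1}=R(S(g),\mu)
\label{resolvent}
\end{equation}
whenever the right hand side is defined.
The function $R(S,\cdot)$ is meromorphic on $\C$ and tends to $\Pi_+$ as
$\mathrm{Im}\,\mu\to+\infty$.

{\em Step 2. Many twists with few effects.}
For $\chi\in\Fp^m$ put $g_\chi=T[\chi_m]\cdots T[\chi_1]$.
The Ramsey theorem for vector spaces \cite{GLR} says that, given $k$ and a
number of colors, there is $m$ such that each coloring of the lines in $\Fp^m$
is constant on the lines of some $k$-dimensional subspace.
Partition the unitary group of $E$ into finitely many cells of diameter less
than $1/k$.
Choose a generator $\chi$ of each line and color the line by the cells
containing $S(g_{\chi}),S(g_{2\chi}),\ldots,S(g_{(p-1)\chi})$.
We obtain subspaces $\Xi_k\subset\Fp^{m}$ of dimension $k$, where $m=m(k)$.
After passing to a subsequence of $k$ there are unitary operators
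$S_1,\ldots,S_{p-1}$ such that $S(g_{s\chi})\to S_s$ as $k\to\infty$, uniformly
for the chosen generators $\chi\in\Xi_k$.
Put $S_0=1$ and
$$
\bar R(\mu)=\frac1{p-1}\sum_{s=1}^{p-1}R(S_s,\mu).
$$

We claim that there is $\mu\in\R$ for which all operators
\begin{equation}
1-\Delta_\mu S_s\Delta_\mu,\qquad 1-(\bar R(\mu)-1)(T[s]-1),
\qquad s\in\Fp,
\label{choice}
\end{equation}
are invertible.
Their determinants are meromorphic in $\mu$.
As $\mathrm{Im}\,\mu\to+\infty$ the operators tend to $1$ and to
$\Pi_++\Pi_-T[s]$ respectively.
By (\ref{block}) no determinant vanishes identically, and the claim follows.
Fix such a $\mu$ and write $\Psi=\Psi_\mu$, $\bar R=\bar R(\mu)$.

{\em Step 3. Two weakly coupled sheets.}
Let $\Omega$ be the dual group of $\Xi_k$.
It is generated by the $m$ coordinate functions.
Let $U_1,\ldots,U_m$ be the translations of $\ell^2(\Omega)$ by these
generators and put $\mathbf g=T(U_m)\cdots T(U_1)$.
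Fourier transformation on $\Omega$ turns $\mathbf g$ into
$\bigoplus_{\chi\in\Xi_k}g_\chi$.
By (\ref{resolvent}) the operator
$$
\mathbf R=(1-\Psi\mathbf g\Psi)^{-1}
$$
on $E\otimes\ell^2(\Omega)$ exists for large $k$ and is bounded uniformly
in $k$.
It is a convolution with a kernel $\mathbf R(x)\in\mathrm{End}(E)$,
$x\in\Omega$.
The value $\mathbf R(0)$ is the average of $R(S(g_\chi),\mu)$ over $\Xi_k$.
Hence $\mathbf R(0)\to\bar R$.
By Parseval's identity $\sum_x\|\mathbf R(x)\|^2$ is bounded.
Since $|\Omega|=p^k$, there are $x_k\ne0$ with $\mathbf R(\pm x_k)\to0$.

Let $W=\Z/p*\Z/p$ with generators $s_1,s_2$ and let $\pi$ be a unitary
representation of $W$ on $\HH$.
Let $U_0$ act on $\ell^2(\Omega)\otimes\HH$ by $\pi(s_1)$ on the sheet $0$, by
$\pi(s_2)$ on the sheet $x_k$, and by $1$ on all other sheets. Then
\begin{equation}
1-\Psi\mathbf g\Psi T(U_0)
=(1-\Psi\mathbf g\Psi)\big(1-(\mathbf R-1)(T(U_0)-1)\big).
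\label{factor}
\end{equation}
The operator $T(U_0)-1$ lives on the two distinguished sheets.
So the second factor is block triangular.
One diagonal block is the identity, and the other is the compression to these
two sheets.
As $k\to\infty$, the norm distance of this compression from
$$
\bigoplus_{i=1,2}\Big(1-(\bar R-1)\big(T(\pi(s_i))-1\big)\Big)
$$
tends to zero uniformly in $\pi$.
The last operator is an orthogonal sum of copies of operators from
(\ref{choice}).
We can therefore fix $k$ such that (\ref{factor}) has an inverse bounded
uniformly in $\pi$.

{\em Step 4. The ring.}
The powers of $\Phi$ are dense in a compact group containing $\Psi$.
They visit each nonempty open subset of this group with bounded gaps.
So for all large $\ell$ we can choose $\ell_0,\ldots,\ell_m\in[\ell,3\ell/2]$
such that $\Phi^{\ell_0}$ and $\Phi^{\ell_m}$ are as close as we like to $\Psi$
and all other $\Phi^{\ell_j}$ are as close as we like to $1$.
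The ring with defects $U_0,\ldots,U_m$ and $z=1$ then has monodromy close to
$\Psi\mathbf g\Psi T(U_0)$.
Hence $\|(1-\MM)^{-1}\|$ is bounded independently of $\ell$ and $\pi$.
Since $m$ is fixed, Proposition \ref{gluing} gives for large $\ell$ a gap which
is uniform in $\pi$.

The translations define an epimorphism $F_N\to\Omega$.
Its kernel $F^1$ is the fundamental group of a connected covering graph in
which the loop carrying $U_0$ lifts to a loop on each sheet.
Sending the loops on the sheets $0$ and $x_k$ to $s_1$ and $s_2$ and collapsing
all other edges defines an epimorphism $\kappa:F^1\to W$.
The representation of the ring is induced from $\pi\circ\kappa$.
Now apply Lemma \ref{virtual} with trivial $\sigma$.
\qed

\begin{theorem}
\label{generic}
Let $M$ be a closed Riemannian manifold with large fundamental group.
Let $P$ be a self-adjoint elliptic differential operator of positive order.

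For every $\lambda\in\R$ outside a countable set there is an expanding tower
over $M$ along which $P$ has a gap at $\lambda$.

Moreover, there is a tower $(M_i)$ over $M$ for which
$\bigcup_i \spec(P^{M_i})$ is nowhere dense in $\R$.
\end{theorem}

{\sc Proof.}
Some finite covering of $M$ gives an admissible triple $(M_0,P_0,h_0)$.
The first assertion follows from Proposition \ref{unsigned} and (G4).

For the second one enumerate the open intervals with rational endpoints as
$I_1,I_2,\ldots$.
Given $(M_{i-1},P_{i-1},h_{i-1})$, choose a point of $I_i$ outside its
exceptional set and let $(M_i,P_i,h_i)$ be the refinement from
Proposition \ref{unsigned}.
Then $\spec_F(P_i)$ misses an open subinterval $J_i\subset I_i$.
By (\ref{monotone}) so does $\spec(P_j)$ for $j\ge i$.
For $j<i$ we have $\spec(P_j)\subset\spec(P_i)$.
Thus the union of all spectra misses every $J_i$.
\qed

{\bf Remark.}
We may start this induction with the triple found in the proof of
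Theorem \ref{main}.
Hence every closed hyperbolic 2- or 3-manifold has a tower of spin coverings
whose Dirac spectra lie in a fixed closed nowhere dense subset of $\R-\{0\}$.


\section{Manifolds with Cusps}

Propositions \ref{signed} and \ref{unsigned} apply to hyperbolic manifolds of
finite volume of any dimension once an admissible triple is given.
In dimension 2 and 3 such a triple can always be found on a finite covering.

\begin{theorem}
\label{cusps}
Let $M$ be a noncompact hyperbolic 2- or 3-manifold of finite volume.
Then some finite covering $X$ of $M$ has a spin structure with the following
properties.
For every $\lambda$ outside a countable set, $D$ has a gap at $\lambda$ along
some tower over $X$.
For some tower over $X$ the union of the Dirac spectra is nowhere dense.
In dimension 2 we can also arrange a tower over $X$ with a gap at $0$.
\end{theorem}

{\sc Proof.}
The first two properties follow as in Theorem \ref{generic} as soon as we have
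an admissible triple $(X,D,h)$.

{\bf The 3-dimensional case.}
The group $\pi_1(M)$ is large \cite{CLR}.
So we may assume that $M$ is oriented and that $\pi_1(M)$ maps onto $F$.
The $k$ cusp groups are abelian and map to cyclic groups
$\langle w_1\rangle,\ldots,\langle w_k\rangle$.
Choose a normal subgroup $F'\subset F$ of finite index $N\ge2$ modulo which
each nontrivial $w_j$ has order at least $2k$.
The group $F'$ is free of rank $N+1$.
Its nontrivial intersections with conjugates of the $\langle w_j\rangle$ fall
into at most $N/2$ conjugacy classes in $F'$.
Dividing them out gives a presentation with at least two more generators than
relators. Such a group is large \cite{BP}.
Hence some finite covering $X$ has an epimorphism $h:\pi_1(X)\to F$ which is
trivial on all cusp groups.
By \cite[Thm.~1 and Cor.~2]{Baer}, $X$ has a spin structure which is nontrivial
along all cusps.

{\bf The 2-dimensional case.}
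After passing to a finite covering, $M$ is conformal to a closed oriented
surface of genus at least two with finitely many points removed.
By Theorem \ref{vanishing} some finite covering $\bar X$ of this closed surface
has a spin structure without harmonic spinors.
Let $X\subset\bar X$ be the preimage of $M$.
The restricted spin structure is nontrivial along all cusps because it extends
over the punctures.
An epimorphism $\pi_1(\bar X)\to F$ makes $(X,D,h)$ admissible.

The complete hyperbolic metric of $X$ is $e^{2f}$ times a smooth metric on
$\bar X$, with $f$ bounded from below.
If $\psi$ is an $L^2$-harmonic spinor on $X$, then $e^{f/2}\psi$ is harmonic
and square integrable for the smooth metric.
Its components are holomorphic or antiholomorphic, so it extends over the
punctures and must vanish.
Thus $D$ is invertible on $X$.
Replacing the triple by the signed refinement from Proposition \ref{signed}
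we obtain an admissible triple with $0\notin\spec_F(D)$.
This gives the third property.
\qed


\end{document}
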